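\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ll}{\mathbb L}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
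\newcommand{\Zz}{\mathbb Z}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\title{The Fourier transform on split symmetric spaces, and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In \cite{HK1}, Hrushovski and Kazhdan introduced an integration theory for valued fields in which two integrals are equal only when the geometry of their domains makes them so. In \cite{HK2} they described the values of this theory, with representation theory as the intended application. A basic test for such an approach is the following question. Suppose that two functions, on two different representations, have matching orbital integrals. Do their Fourier transforms match as well?

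For endoscopic Lie algebras, the affirmative answer is the step from which Waldspurger \cite{Wa} derived the existence of transfer. For forms of a division algebra, a motivic version was proved in \cite{HK3}. The question is local, but both proofs pass through a global field and Poisson summation, and the first also needs the fundamental lemma \cite{Ng}.

Here we prove a theorem of this type for the split symmetric spaces of all reductive groups, and deduce the existence of transfer. The two representations belong to Langlands dual groups. The proof is local, and the reason for the identity is geometric. Both Fourier transforms are integrals of the same exponential function over two varieties fibred over the same base, and the fibres are dual abelian varieties up to explicit finite groups.

Let $F$ be a finite extension of $\Qq_p$, for any $p$, and let $\psi$ be a nontrivial character of $F$. Let $G$ be a quasi-split connected reductive group over $F$, of absolute rank $r$, with a pinning. Let $\theta$ be its Chevalley involution, normalized as in \S\ref{kostant}. Write $K=G^\theta$, and let $\fg=\fk\oplus\fp$ be the decomposition into eigenspaces. The space $\fp$ contains a Cartan subalgebra of $\fg$. The Chevalley map $\chi:\fp\to\fc=\ft/W$ has a Kostant section $\kappa$. For $a$ in the regular semisimple locus $\fc^\rs$, the stabilizer of $\kappa(a)$ in $K$ is the group $J_a=T_a[2]$ of $2$-torsion points of a maximal torus.

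Each class $u\in H^1(F,K)$ gives twisted forms $K_u,\fk_u,\fp_u$. Let
\[
\cS=\bigoplus_u C_c^\infty(\fp_u(F)).
\]
The $K_u(F)$-orbits above $a\in\fc^\rs(F)$, for all $u$ together, are parametrized by $H^1(F,J_a)$, with $\kappa(a)$ as the origin. If $X\in\fp_u(F)$ represents the class $\xi$, the orbital integral of $f=(f_u)\in\cS$ is
\[
O_f(a,\xi)=\int_{K_u(F)}f_u(gX)\,dg .
\]
The Fourier transforms of the spaces $\fp_u(F)$, each multiplied by the Weil index of $\fk_u$, give an automorphism $\cF$ of $\cS$. See \S\ref{measures} for the precise definition.

Let $G'$ be the quasi-split group over $F$ with the dual root datum, also with a pinning. Objects attached to $G'$ carry a prime. An invariant form identifies $\fc'$ with $\fc$. The groups $J_a$ and $J'_a$ are then Cartier dual, and local duality gives a perfect pairing
\[
(\ ,\ ):H^1(F,J_a)\times H^1(F,J'_a)\to\{\pm1\}.
\]
Say that $f\in\cS$ \emph{matches} $f'\in\cS'$ if, for all $a\in\fc^\rs(F)$ and all $\eta\in H^1(F,J'_a)$,
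\begin{equation}\label{match}
O_{f'}(a,\eta)=\frac{|2|^{r/2}}{\#J_a(F)}\sum_{\xi\in H^1(F,J_a)}(\xi,\eta)\,O_f(a,\xi).
\end{equation}
This relation is symmetric in $G$ and $G'$.

\begin{thm}\label{main}
\begin{enumerate}
\item Every $f\in\cS$ matches some $f'\in\cS'$, and conversely.
\item If $f$ matches $f'$, then $\cF f$ matches $\cF'f'$.
\end{enumerate}
\end{thm}

The statement has content even when $G'=G$. For $G=GL_n$, the spaces $\fp_u$ consist of the self-adjoint operators on the quadratic spaces of dimension $n$. The orbits with separable characteristic polynomial $a$ are parametrized by the square classes of $F[x]/(a)$, and the pairing is the Hilbert symbol of this algebra. By (1), the space of orbital integrals of symmetric matrices is carried to itself by the finite Fourier transform for the Hilbert symbol. For $SL_3$ one obtains a statement about binary quartic forms, and for $E_8$ one about the half-spin representation of dimension $128$.

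The formula \eqref{match} should be compared with the work of O'Dorney \cite{OD1}, \cite{OD2}. He introduced the Fourier transform on the cohomology of a finite stabilizer as the local mechanism behind the Ohno--Nakagawa identities. He computed it for particular lattices in several classical representations, among them binary quartic forms, where the prime $2$ is the main difficulty. In his language, part (1) says that on a split symmetric space every local weighting has a dual weighting, at every prime, once pure inner forms are allowed.

Compatibility with the Fourier transform has also been studied for representations with connected generic stabilizer \cite{KP}, and for the Jacquet--Rallis transfer \cite{Zh}. For endoscopy on other symmetric varieties see \cite{HL}. In these theories an orbital integral is weighted by one character at a time, whereas in \eqref{match} the characters on one side are the orbits on the other. We know of no earlier transfer theorem between Langlands dual symmetric spaces of arbitrary rank.

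Several ingredients of the proof are borrowed. The Lax matrices $z^{-1}Z+Y+zX$ come from the theory of integrable tops \cite{RS}, and moduli spaces with a scaling action like ours appear in \cite{BBMY}. The duality of Hitchin fibres for dual groups is due to Donagi and Pantev \cite{DP}. We need a version with two framed orbifold points, and we prove it by their topological method. The use of Tate duality on Hitchin fibres, and the comparison of volumes of dual abelian varieties, are due to Groechenig, Wyss and Ziegler \cite{GWZ}. The passage from (2) to (1) follows the plan of \cite{Wa} and \cite{Zh}. What joins these is Proposition \ref{phase}, which writes the Fourier transform of an orbital integral exactly as an integral over a Hitchin system defined over $F$.

The theorem concerns the numerical values of the integrals. We do not claim that it holds in the value ring of \cite{HK2}, since Tate duality is not a cut-and-paste relation. Also, part (1) is an existence statement, and does not name the function that matches a given lattice.

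\section{Orbital integrals on a split symmetric space}

\subsection{The Kostant section}\label{kostant}

Let $T$ be the maximal torus of the pinning, $X_*$ its group of cocharacters, and $W$ the Weyl group. Let $SL_2\to G$ be the principal homomorphism. Its restriction to the diagonal torus is $2\rho^\vee$. Let $e_+,e_-\in\fg(F)$ be the images of the standard nilpotent matrices, and $n\in G(F)$ the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $\sigma$ be the pinned automorphism acting on $X_*$ by $-w_0$, and put
\[
\theta=\Ad(\rho^\vee(-1))\circ\sigma .
\]
On the principal $SL_2$, $\theta$ is conjugation by $\mathrm{diag}(1,-1)$. Hence $e_\pm\in\fp$, the cocharacter $2\rho^\vee$ takes values in $K$, and $\theta(n)=n\cdot2\rho^\vee(-1)$. The last factor is central, so $\Ad(n)$ preserves $K$ and $\fp$.

Let $\kappa:\fc\to e_++\fg^{e_-}$ be the section of \cite{Ko}. Write $t\cdot a$ for the action on $\fc$ induced by homotheties. Then
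\begin{equation}\label{scale}
t\,\kappa(a)=\Ad(\rho^\vee(t))\,\kappa(t\cdot a).
\end{equation}
The centralizers in $G$ of the elements $\kappa(a)$ form a smooth commutative group scheme over $\fc$, the regular centralizer. The regular elements of $\fg$, modulo $G$, form a gerbe over $\fc$ banded by it \cite[\S\S2.1--2.2]{Ng}. Its fibre $T_a$ at $a\in\fc^\rs$ is the twist of $T$ by the fibre of $\ft\to\fc$ over $a$.

\begin{lem}\label{basic}
\begin{enumerate}
\item $\kappa(\fc)\subset\fp$, and $\theta$ acts on the centralizer of $\kappa(a)$ by inversion.
\item Semisimple elements of $\fp(\bar F)$ with the same image in $\fc$ are conjugate under $K(\bar F)$.
\item The map $K\times\fc\to\fp$, $(g,a)\mapsto g\kappa(a)$, is \'etale, with constant Jacobian up to sign.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $-\theta$ preserves $\chi$ and the slice $e_++\fg^{e_-}$, so it fixes the slice pointwise. For $a\in\fc^\rs$ it acts on $\mathrm{Lie}\,T_a$ as an element of the Weyl group that fixes a regular element, hence trivially. The general case follows by density.

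(2) Let $a\in\fc^\rs$ and $g\kappa(a)\in\fp$. Then $g^{-1}\theta(g)$ lies in $T_a$, so it equals $t^{-2}=t^{-1}\theta(t)$ for some $t\in T_a$, and $gt^{-1}\in K$. This is the regular case. It shows that the Weyl group of $T_a$ is realized in $K$. Every semisimple element of $\fp$ is $K$-conjugate into the Cartan subspace $\mathrm{Lie}\,T_a$ \cite{KR}, so the general case follows.

(3) By \cite{Ko}, $\fg=[\fg,\kappa(a)]\oplus\fg^{e_-}$ for every $a$. Hence $\fp=[\fk,\kappa(a)]\oplus\fg^{e_-}$. For $a\in\fc^\rs$ the map $\ad\kappa(a)$ is injective on $\fk$, so $\dim\fk+r=\dim\fp$. The Jacobian at $(1,a)$ is thus a polynomial in $a$ without zeros.
\end{proof}

\subsection{Measures and the two transforms}\label{measures}

Fix a positive definite form on $X_*\otimes\Qq$, invariant under $W$ and the Galois group. It extends to a nondegenerate invariant form $\langle\ ,\ \rangle$ on $\fg$. On $\fg'$ we use the dual form. We obtain an isometry $\nu:\ft\to\ft'$, by which we identify $\fc$ with $\fc'$. The function $q(X)=\frac12\langle X,X\rangle$ descends to $\fc$ and is the same for the two groups.

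Write $\fc=\fz\times\fc_\der$, where $\fz$ is the centre of $\fg$. Choose homogeneous coordinates $p_1,\dots,p_r$ on $\fc$ adapted to this product, of degrees $d_1,\dots,d_r$. Let $da$ be a Haar measure in these coordinates.

On $\fp_u(F)$ and $\fk_u(F)$ we use the self-dual measures for $\psi\langle\ ,\ \rangle$. The latter determines a Haar measure on $K_u(F)$. By Lemma \ref{basic}(3), we can multiply these Haar measures by a constant independent of $u$ so that
\begin{equation}\label{weyl}
\sum_u\int_{\fp_u(F)}f_u(X)\,dX=\int_{\fc^\rs(F)}\frac1{\#J_a(F)}\sum_\xi O_f(a,\xi)\,da .
\end{equation}

The pairs $(a,\xi)$ form a finite covering of $\fc^\rs(F)$. Let $\cH$ be its $L^2$ space for the measure on the right of \eqref{weyl}. The group $K_u(F)$ acts properly on $\fp_u^\rs(F)$, so $O_f$ is locally constant. Let $\cS^\rs\subset\cS$ consist of the functions supported in the regular semisimple set. Their orbital integrals are exactly the locally constant, compactly supported functions of $(a,\xi)$.

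Let $\cT$ be the operator on the right of \eqref{match}, so that matching means $O_{f'}=\cT O_f$. For a finite Galois module $B$ with Cartier dual $B^D$, local duality and the Euler characteristic formula \cite[I.2]{Mi} give
\begin{equation}\label{euler}
\#H^1(F,B)=\frac{\#B(F)\cdot\#B^D(F)}{|\#B|},
\end{equation}
where $|\cdot|$ is the normalized absolute value of $F$. It follows that $\cT:\cH\to\cH'$ is unitary, with inverse $\cT'$. Clearly every $f\in\cS^\rs$ matches some $f'\in\cS'^{\,\rs}$.

Let $\gamma_u$ be the integral of $\psi\circ q$ over a sufficiently large lattice in $\fk_u(F)$. This is the Weil index, a complex number of modulus $1$. Put
\[
\hat f_u(Z)=\int f_u(X)\,\psi\langle X,Z\rangle\,dX,\qquad \cF f=(\gamma_u\hat f_u)_u\circ\Ad(n).
\]
Here $\Ad(n)$, being an automorphism of $(K,\fp)$, permutes the twisted forms. The resulting maps between them are determined up to the groups $K_u(F)$, and we fix a choice. Thus
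\begin{equation}\label{OF}
O_{\cF f}(b,\zeta)=\gamma_u\int_{K_u(F)}\hat f_u(gZ)\,dg,
\end{equation}
where $Z\in\fp_u(F)$ has class $\zeta$ relative to the origin $\Ad(n)\kappa(b)$.

\subsection{Square integrability}

Let $T_0$ be a maximal torus of $K^\circ$ over $\bar F$. For $\lambda\in X_*(T_0)\otimes\Rr$ and a representation $V$ of $T_0$, let $|\lambda|_V$ be the sum of $|\beta(\lambda)|$ over the weights $\beta$ of $V$, with multiplicity. The weak form of the next inequality is the temperedness criterion of \cite{BK}. The last step of the proof is modelled on Vogan's treatment of lowest $K$-types \cite{Vo}.

\begin{lem}\label{ineq}
$|\lambda|_\fp>|\lambda|_\fk$ for $\lambda\ne0$.
\end{lem}

\begin{proof}
Put $e(\lambda)=|\lambda|_\fp-|\lambda|_\fk$. We use only that $\fp$ contains a Cartan subalgebra, and argue by induction on $\dim\fg$. We may assume $\fg$ is semisimple.

Suppose $\lambda$ centralizes a nonzero semisimple $s\in\fp$. Then $\ad s:\fk/\fk^s\to\fp/\fp^s$ is an isomorphism preserving $\lambda$-weights. So $e(\lambda)$ can be computed in $\fg^s$, and it is positive by induction. The centralizer of $T_0$ in $\fg$ is a Cartan subalgebra. Hence this argument applies to every $\lambda$, unless $T_0$ is a maximal torus of $G$.

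In the remaining case, call a root compact or noncompact according as its root space lies in $\fk$ or in $\fp$. In rank one the roots are noncompact and the lemma is clear. In higher rank, let $\lambda$ minimize $e$ on the unit sphere, and suppose $e(\lambda)\le0$.

No noncompact root $\beta$ vanishes at $\lambda$, for we could then take $s=e_\beta+e_{-\beta}$. If a compact root $\beta$ vanished at $\lambda$, we would have
\[
e(\lambda+\epsilon\beta^\vee)+e(\lambda-\epsilon\beta^\vee)\le2e(\lambda)-\epsilon
\]
for small $\epsilon>0$. The vectors on the left have length $1+O(\epsilon^2)$, so this contradicts minimality. Thus every minimizer is regular.

On the chamber of $\lambda$ we have $e=-4(\rho_c-\rho_n)$, where $\rho_c,\rho_n$ are the half sums of the positive compact and noncompact roots. By minimality, $4(\rho_c-\rho_n)$ is proportional to $\lambda$, with factor $-e(\lambda)$. If $e(\lambda)=0$, then $e$ vanishes on the closed chamber and there is a singular minimizer. If $e(\lambda)<0$, the integral weight $\rho_c-\rho_n=\rho-2\rho_n$ is strictly dominant, so $-2\rho_n$ is dominant. This forces $\rho_n=0$, so $\fp=0$. Both conclusions are impossible.
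\end{proof}

\begin{cor}\label{unitary}
$O_f\in\cH$ for every $f\in\cS$. The rule $O_f\mapsto O_{\cF f}$ is well defined, and extends to a unitary operator $\cF$ on $\cH$.
\end{cor}

\begin{proof}
Let $\varpi$ be a uniformizer. By the Cartan decomposition, there is a compact set $C$ such that $K_u(F)$ is the union of the sets $C\lambda(\varpi)C$, with $\lambda$ running over the cocharacters of a maximal split torus. Such a set has volume $O(|\varpi|^{-|\lambda|_\fk/2})$. On it, the $L^2$ matrix coefficient $(gf_1,f_2)$ of two test functions is $O(|\varpi|^{|\lambda|_\fp/2})$, because $\fp$ is self-dual.

By Lemma \ref{ineq}, the matrix coefficients of $|f_1|$ and $|f_2|$ are integrable. So \eqref{weyl} gives
\[
(O_{f_1},O_{f_2})_\cH=\sum_u\int_{K_u(F)}(gf_{1,u},f_{2,u})\,dg .
\]
The right side is unchanged when $\cF$ is applied to $f_1$ and $f_2$. Finally, the functions $O_f$ are dense in $\cH$, and $\cF$ is bijective on $\cS$.
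\end{proof}

\section{The Fourier transform as an integral over a Hitchin system}

\subsection{Higgs bundles}

Let $z$ be the coordinate on $\Pp^1$ and $D=[0]+[\infty]$. By a \emph{Higgs bundle} we mean a $G$-torsor $E$ on $\Pp^1$, a $\theta$-semilinear involution of $E$ covering $z\mapsto-z$, and an invariant section $\phi$ of $\ad(E)(D)$. We require the involution to have a geometric fixed point over $0$ and over $\infty$. This condition is open and closed in families, since the twisted conjugacy classes in $\{g:g\theta(g)=1\}$ are open.

The fixed points over $0$, or over $\infty$, form a $K$-torsor, whose points we call \emph{frames}. In a frame, the polar coefficient of $\phi$ is an element of $\fp$. On the trivial torsor we have
\begin{equation}\label{lax}
\phi=z^{-1}Z+Y+zX,\qquad Z,X\in\fp,\quad Y\in\fk .
\end{equation}

Let $\cA$ be the space of maps $\alpha$ from the affine line to $\fc$ such that each $p_i\circ\alpha$ is a polynomial of degree at most $d_i$. The constant terms form a point $b\in\fc$, and the coefficients of degree $d_i$ form a point $a\in\fc$. For a Higgs bundle, $\chi(z\phi)$ is a function of $w=z^2$. It defines a point $h(E,\phi)$ of $\cA$, and $b,a$ are the invariants of the polar coefficients at $0,\infty$. Let $S(\alpha)$ be the coefficient of $w$ in $q(\alpha(w))$. We also write $S$ for $S\circ h$. In the case of \eqref{lax},
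\[
S=\langle X,Z\rangle+q(Y).
\]
Both $\cA$ and $S$ are the same for $G$ and $G'$.

Every $\alpha$ comes from a Higgs bundle $E_\alpha$. Take the trivial torsor on each of the two standard charts, with the fields
\[
z^{-1}\Ad(n)\,\kappa(\alpha(z^2))\quad(z\ne\infty),\qquad z\,\kappa(z^{-2}\cdot\alpha(z^2))\quad(z\ne0).
\]
By \eqref{scale}, the first is obtained from the second by $g(z)=n\cdot 2\rho^\vee(z)^{-1}$. Since $\theta(g(-z))=g(z)$, the two glue to a Higgs bundle. It comes with frames in which the polar coefficients are $\Ad(n)\kappa(b)$ and $\kappa(a)$.

Let $\cA^\diamond\subset\cA$ be the open set where $a,b\in\fc^\rs$ and the discriminant of $\alpha(w)$ has simple zeros. Let $\cA_b\subset\cA$ be the subspace with constant term $b$. For $b\in\fc^\rs$, the set $\cA^\diamond$ is dense in $\cA_b$. Indeed, the coordinates on $\fc_\der$ have degree at least $2$, so their $1$-jets at a point $w\neq 0,\infty$ can be prescribed freely. As the discriminant is reduced, a multiple zero at a given point is a condition of codimension two.

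Call $\phi$ \emph{regular} if its values and its two polar coefficients are regular elements of $\fg$. Every Higgs bundle over $\cA^\diamond$ is regular, because the discriminant vanishes to order at least two at an irregular element.

\subsection{The moduli space}

Fix $Z\in\fp_u(F)$ above $b\in\fc^\rs(F)$. Twisting $(G,\theta)$ by $u$ changes neither the category of Higgs bundles nor the collection of pure inner forms. So for the rest of this section we drop $u$ and write $Z\in\fp(F)$. The Kostant section will be used only after extension of scalars. Let $T_Z$ be the centralizer of $Z$ in $G$, and $\ft_Z\subset\fp$ its Lie algebra.

Let $\cM$ be the stack of Higgs bundles with a frame at $0$ in which the polar coefficient is $Z$. On the open set where $E$ is geometrically trivial, the frame extends uniquely to a trivialization of $E$. By \eqref{lax} this open set is the affine space $\fk\times\fp$. We call it the \emph{big cell}.

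\begin{lem}\label{proper}
$\cM$ is an algebraic space, and $h:\cM\to\cA_b$ is proper.
\end{lem}

\begin{proof}
$\cM$ is an algebraic stack locally of finite type. An automorphism of a geometric point centralizes $\phi$, so it is generically semisimple. Its characteristic polynomial in a faithful representation is constant along $\Pp^1$, and it is the identity at $0$. Hence it is trivial, and $\cM$ is an algebraic space.

\emph{Finite type.} Over an algebraically closed field, $E$ is given by a dominant cocharacter $\lambda$. The involution forces $\sigma\lambda=\lambda$, so $\lambda$ has no central component. Suppose that $\beta(\lambda)>2$ for some simple root $\beta$. The set of all such $\beta$ defines a proper parabolic subalgebra bundle in $\ad(E)$. This bundle is preserved by the involution, and it contains $\phi$ for reasons of degree. At $z=0$ we get a proper $\theta$-stable parabolic subalgebra containing $\ft_Z$. This is impossible, since $\theta=-1$ on $\ft_Z$. So only finitely many $\lambda$ occur.

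Now let $R$ be a discrete valuation ring over $F$, with fraction field $R_0$ and residue field $k$, and let $\alpha\in\cA_b(R)$. We may replace $R$ by an extension. Let $\eta$ be the generic point of the special fibre of the $w$-line over $R$. Since $\alpha(0)=b$, $\alpha$ is regular semisimple at $\eta$. So the automorphisms of $E_\alpha$ form a torus $\mathbf T$ near $\eta$. Over $k(w)$ this torus is anisotropic, because the inertia group at $w=0$ acts on its cocharacters by $-1$.

\emph{Uniqueness of limits.} The isomorphisms between two $R$-points over $\alpha$ form a $\mathbf T$-torsor near $\eta$. An isomorphism over $R_0$ has a valuation at $\eta$, which is a cocharacter of $\mathbf T$ defined over $k(w)$. This cocharacter vanishes. So the isomorphism extends over $\eta$, and then over the remaining points of $\Pp^1_R$, which have codimension two.

\emph{Existence of limits.} An $R_0$-point over $\alpha$ differs generically from $E_\alpha$ by a $\mathbf T$-torsor over $R_0(w)$. By Tsen's theorem this torsor becomes trivial after a finite extension of $R_0$. Gluing with $E_\alpha$, we extend the point to the complement of finitely many closed points of $\Pp^1_R$. A torsor under a reductive group extends across such points of a regular surface \cite[6.13]{CS}. The involution and $\phi$ then extend as well. So does the frame, because the frames with polar coefficient $Z$ form a finite \'etale scheme over $R$.
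\end{proof}

It follows that $h$ is proper on $F$-points, and that $\cM(F)$ is Hausdorff \cite[\S5]{Co}.

\subsection{The volume form}

Let $\widetilde\cM\to\cM$ be the $K$-torsor of frames at $\infty$, and $\ev:\widetilde\cM\to\fp$ the polar coefficient there. Deformations along the fibres of $\ev$ are governed by the complex
\[
\cD=\bigl[\ad(E)(-D)\xrightarrow{\ \ad\phi\ }\ad(E)\bigr]\]
in degrees $0,1$. In the rest of this section, cohomology on $\Pp^1$ always means the part invariant under the involution. Let $\Theta$ be the tangent space to the fibres of $(a,b):\cA\to\fc\times\fc$.

\begin{lem}\label{form}
\begin{enumerate}
\item $\ev$ is smooth, and Serre duality gives a nondegenerate pairing on its relative tangent bundle $H^1(\cD)$.
\item On the big cell, $H^1(\cD)$ is an extension of $\fk$ (variation of the frame at $\infty$) by an isotropic copy of $\fk$ (variation of $Y$). The two are paired by $\pm\langle\ ,\ \rangle$.
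\item If $\phi$ is regular, $dh$ gives an exact sequence
\[
0\to\Theta^*\to H^1(\cD)\to\Theta\to0 .
\]
Here $\Theta^*=\bigoplus_iH^1(\cO(-d_iD))$ is embedded by the gradients $\nabla p_i(\phi)$. It is isotropic, and is paired with $\Theta$ by Serre duality, up to sign.
\end{enumerate}
\end{lem}

\begin{proof}
A section of $\ad(E)(-D)$ commuting with $\phi$ is nilpotent and generically semisimple, so $H^0(\cD)=0$. The invariant form $dz/z$ identifies $\cO(-D)$ with the canonical bundle. Thus $\langle\ ,\ \rangle$ makes $\cD$ its own Serre dual, and $H^2(\cD)=0$. This gives (1).

For (2), use the exact sequence
\[
0\to H^0(\fg\otimes\cO)\to H^1(\cD)\to H^1(\fg\otimes\cO(-D))\to0.
\]

For (3), the gradients of the $p_i$ at a regular element form a basis of its centralizer \cite{Ko}. They identify the kernel of $\ad\phi$ in $\cD$ with $\bigoplus\cO(-d_iD)$. Dually, the maps $dp_i=\langle\nabla p_i(\phi),\cdot\rangle$ identify the cokernel with $\bigoplus\cO((d_i-1)D)$. In both sums the involution is twisted by $(-1)^{d_i}$ on the $i$-th term. The invariant sections of the cokernel form $\Theta$.
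\end{proof}

The determinant of this pairing, together with the determinants of the forms on $\fp$ and $\fk$, trivializes the square of the canonical bundle of the smooth space $\cM$. We obtain a smooth positive measure $\mu$ on $\cM(F)$. By (2), after scaling by a constant independent of $u$ and $Z$, we have $\mu=dY\,dX$ on the big cell.

The big cell contains a regular point. Indeed, over $\bar F$ we may take $Z=\Ad(n)\kappa(b)$, and then $z^{-1}Z+ze_+$ is regular, since every element of $-e_-+\mathrm{Lie}\,B$ is regular for the Borel subgroup $B$ of the pinning. By (3), $h$ is smooth at such a point, so the big cell dominates $\cA_b$. \emph{From now on we discard the connected components of $\cM$ that do not dominate $\cA_b$.} This affects neither the big cell nor the fibres over $\cA^\diamond$, and $h^{-1}(\cA^\diamond)$ now has full measure.

\subsection{Stationary phase}

\begin{lem}\label{crit}
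Every critical point of $S$ along the fibres of $\ev$ lies over the big cell, and satisfies $Y=0$, $X\in\ft_Z$.
\end{lem}

\begin{proof}
The variation of $S$ is $\mathrm{Res}_0\langle\phi,\delta\phi\rangle\,dz/z$. Up to sign, this is the pairing with the class in $H^1(\cD)$ of the \v Cech cocycle $\phi|_{\Pp^1\setminus D}$. At a critical point this class vanishes. So $\phi=\phi_0+\phi_\infty$, where $\phi_0,\phi_\infty$ are invariant and commute with $\phi$, the section $\phi_0$ has no pole outside $\infty$ and vanishes at $0$, and $\phi_\infty$ has no pole outside $0$ and vanishes at $\infty$.

Then $z\phi_\infty$ is a global section of $\ad(E)$, with value $Z$ at $0$. Its invariants are constant, so it defines a reduction of $E$ to $T_Z$. This reduction is preserved by the involution. As $\theta$ inverts $T_Z$, its degree is zero. Hence $E$ is trivial and $\phi_\infty=z^{-1}Z$. Now $\phi_0=Y+zX$ vanishes at $0$ and commutes with $Z$.
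\end{proof}

The multiplicative group acts on $\cM$ by $\phi(z)\mapsto t\phi(tz)$, and on $\cA_b$ by $\alpha(w)\mapsto\alpha(t^2w)$. On the big cell the action is $(Y,X)\mapsto(tY,t^2X)$. It multiplies $S$ by $t^2$, and $\mu$ by a power of $|t|$. Let $\Omega\subset\cA_b(F)$ be the set where all nonconstant coefficients are integral, and let $\Omega_t$ be its image under $t$.

The polar coefficient at $\infty$ of a point of $\cM(F)$ is a rational orbit in one of the twisted forms of $\fp$. So for $f\in\cS^\rs$, extending $O_f$ by zero, we get a bounded function $O_f\circ\ev$ on $\cM(F)$.

\begin{prop}\label{phase}
Let $f\in\cS^\rs$, and let $\zeta$ be the class of $Z$ as in \eqref{OF}. For $|t|$ large,
\[
O_{\cF f}(b,\zeta)=\int_{h^{-1}(\Omega_t)}\psi(S)\,(O_f\circ\ev)\,d\mu .
\]
\end{prop}

\begin{proof}
The set of $X\in\ft_Z(F)$ with $h(z^{-1}Z+zX)\in\Omega$ is a compact open neighbourhood of $0$ in $\ft_Z(F)$. Write it as $U\cap\ft_Z(F)$, with $U$ compact and open in $\fp(F)$. Let $U_0$ be a lattice in $\fk(F)$. By Lemma \ref{proper}, the function
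\[
d=1_{h^{-1}(\Omega)}-1_{U_0\times U}
\]
on $\cM(F)$ is locally constant with compact support. By Lemma \ref{crit}, its support contains no critical point.

We claim that $\int d\cdot\psi(t^2S)\cdot(\Phi\circ\ev)\,d\mu=0$ for $|t|$ large, simultaneously for all bounded measurable invariant functions $\Phi$. Write $d\cdot\mu$ as a sum of direct images of smooth compactly supported measures on the twisted forms $\widetilde\cM_v(F)$, $v\in H^1(F,K)$, supported above the support of $d$. The map $(\ev,S)$ is a submersion there. So it takes each of these measures to a locally constant, compactly supported density on $\fp_v(F)\times F$. The Fourier transform of such a density in the last variable has compact support, which proves the claim.

Now apply the action of $t$. The claim shows that for $|t|$ large the integral in the proposition equals
\[
\int_{tU_0}\psi(q(Y))\,dY\cdot\int_{t^2U}\psi\langle X,Z\rangle\,O_f(X)\,dX .
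\]
The first factor is the Weil index of $\fk$. For the second, write $1_{t^2U}\cdot\psi\langle\cdot,Z\rangle=\hat e_t$. Then $e_t$ has integral $1$, and its support shrinks to $Z$. Both $f$ and $e_t$ are supported in the regular semisimple set, where the action is proper. So we may interchange integrals, and the second factor is
\[
\int e_t(Z_1)\int_{K(F)}\hat f(gZ_1)\,dg\,dZ_1 .
\]
The inner integral is constant near $Z$, and we conclude by \eqref{OF}.
\end{proof}

\section{Duality of the fibres}

\subsection{The fibres as torsors}

We return to the quasi-split group $G$. Fix $\alpha\in\cA^\diamond(F)$, and put $J=J_a\times J_b$. Let $C$ be the $w$-line. Let $\cJ^+$ be the sheaf on $C$ of automorphisms of $E_\alpha$. By Lemma \ref{basic}(1), it consists of the sections $g$ of the regular centralizer along $\alpha(z^2)$ with $g(-z)=g(z)^{-1}$. Let $\cJ$ be the subsheaf of sections that are trivial at $0$ and $\infty$. The quotient $\cJ^+/\cJ$ has stalks $J_b$ and $J_a$ at these two points.

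Every Higgs bundle over $\alpha$ is regular, hence locally isomorphic to $E_\alpha$. (At $0$ and $\infty$, Lemma \ref{basic}(2) gives an invariant isomorphism of the fibres. It extends to a neighbourhood by smoothness, since $2$ is invertible.) Let $P$ be the space of Higgs bundles over $\alpha$ equipped with frames in which the polar coefficients are $\Ad(n)\kappa(b)$ and $\kappa(a)$. It is thus the space of $\cJ$-torsors on $C$. By Lemmas \ref{proper} and \ref{form}, it is a proper commutative group over $F$ with Lie algebra $\Theta^*$. Change of frames is translation by a homomorphism
\[
\iota:J\to P .
\]

If we prescribe instead polar coefficients of classes $(\xi,\zeta)\in H^1(F,J)$, we obtain the $P$-torsor of class $\iota(\xi,\zeta)$. Fix a Haar measure on $\Theta(F)$, and give $P(F)$ the Haar measure determined by the dual measure on $\Theta^*(F)$. The volume of the set of $F$-points of this torsor is
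\[
k_\alpha(\xi,\zeta)=\vol P(F)\cdot1_N(\xi,\zeta),\qquad N=\ker\bigl(H^1(F,J)\to H^1(F,P)\bigr).
\]
By \eqref{weyl}, Lemma \ref{form}(3) and Fubini's theorem, Proposition \ref{phase} becomes
\begin{equation}\label{kernel}
O_{\cF f}(b,\zeta)=c_G\int_{\Omega_t}\psi(S(\alpha))\,\frac1{\#J_a(F)}\sum_\xi O_f(a,\xi)\,k_\alpha(\xi,\zeta)\,d\alpha .
\end{equation}
The integral converges absolutely, and $c_G>0$ depends only on the normalization of the measures. It remains to compare $k_\alpha$ with $k'_\alpha$.

\subsection{The lattices}

Let $A$, $A'$ be the identity components of $P$, $P'$. They are abelian varieties with the same Lie algebra $\Theta^*$. We write $B^\vee$ for the dual of an abelian variety $B$.

\begin{prop}\label{lattice}
There is an isogeny $\lambda:A\to A'^\vee$ over $F$ with the following properties. Put $\Pi=\ker\lambda$ and $\Pi'=\ker\lambda^\vee$.
\begin{enumerate}
\item The maps $A\times J\to P$ and $A'\times J'\to P'$ are surjective. Their kernels $L$ and $L'$ lie in the Cartier dual groups $\Pi\times J$ and $\Pi'\times J'$, and are exact annihilators of each other.
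\item There is a quasi-isogeny $\nu:A\to A'$ over $F$, inducing the identity on $\Theta^*$, such that $\lambda\nu^{-1}:A'\to A'^\vee$ is symmetric.
\item $\#L'$ and $\deg(\lambda\nu^{-1})$ do not depend on $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $\bar F$ with $\Cc$. Let $\Delta\subset C$ be the set of zeros of the discriminant, and let $j:C^\circ\to C$ be the complement of $\Delta\cup\{0,\infty\}$. On $C^\circ$ the sheaf $\cJ$ is a torus. Let $\Ll$ be its local system of cocharacters. The monodromy of $\Ll$ is $-1$ around $0$ and $\infty$. Around $x\in\Delta$ it is the reflection $s_\beta$ in a root $\beta=\beta_x$. The local system $\Ll'$ is dual to $\Ll$. Put
\[
V=H^1(C,j_*\Ll_\Qq)\subset H^1(C^\circ,\Ll_\Qq).
\]

A class $c\in H^1(C^\circ,\Ll)$ has a local component $c_x$ at each puncture, lying in the coinvariants of the local monodromy. Define
\[
\Lambda=\{c\in H^1(C^\circ,\Ll):\ c_x\in\Zz\beta^\vee/(1-s_\beta)X_*\ \text{ for all }x\in\Delta\}.
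\]
The components at $\infty$ and $0$ lie in $X_*/2X_*$, which we identify with $J_a$ and $J_b$. So we have a map $\Lambda\to V\oplus J$. Pair $V\oplus J$ with $V'\oplus J'$, with values in $\Qq/\Zz$, using the cup product on the first summands and Cartier duality on the second.

The torsion subsheaves $\cJ_\tor\subset\cJ^+_\tor$ lie in $j_*(\Ll\otimes\Qq/\Zz)$. At $x\in\Delta$ the regular centralizer is the product of $\ker\beta$ and a unipotent group. So both sheaves have there the stalk
\[
Z_x=\{t\in X_*\otimes\Qq/\Zz:\beta(t)=0\}.
\]
At $0$ and $\infty$, the stalk of $\cJ_\tor$ is zero and that of $\cJ^+_\tor$ is $\frac12X_*/X_*$. The quotient $\cJ/\cJ_\tor$ is a sheaf of $\Qq$-vector spaces, and $H^0(C,\cJ)=0$. Hence $P_\tor=H^1(C,\cJ_\tor)$. We compute this group in two ways.

\emph{First computation.} Consider the complex $\cK=[j_*\Ll_\Qq\to\cJ^+_\tor]$, in degrees $0,1$. The natural map $\cK\to Rj_*\Ll$ is an isomorphism on the cohomology sheaves of degree $0$. In degree $1$, at $x\in\Delta$, it is up to sign the injection
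\[
\{v\in X_*\otimes\Qq:\beta(v)\in\Zz\}\big/\bigl(X_*+(\ker\beta)_\Qq\bigr)\longrightarrow X_*/(1-s_\beta)X_*,\qquad v\mapsto\beta(v)\beta^\vee .
\]
At $0$ and $\infty$ it is bijective. Hence $H^1(C,\cK)=\Lambda$. Also $H^2(C,\cK)=0$, because the local coinvariants at $0$ surject onto the global coinvariants $H^2(C,j_*\Ll)$.

The quotient of $\cK$ by $\cJ_\tor[-1]$ is $j_*\Ll_\Qq\oplus(\cJ^+/\cJ)[-1]$. So we get an exact sequence
\begin{equation}\label{presentation}
0\to\Lambda\to V\oplus J\to P_\tor\to0 ,
\end{equation}
in which the map on $J$ is $\iota$.

\emph{Second computation.} The quotient of $\cJ_\tor$ by $j_!(\Ll\otimes\Qq/\Zz)$ is $\bigoplus_{x\in\Delta}Z_x$. So $P_\tor$ is the quotient of
\[
H^1_c(C^\circ,\Ll\otimes\Qq/\Zz)=\Hom\bigl(H^1(C^\circ,\Ll'),\Qq/\Zz\bigr)
\]
by the images of the $Z_x$ under the boundary maps. These boundary maps are adjoint to the maps $c'\mapsto c'_x$. Now $c'_x$ is represented by a character of $T$, and it annihilates $Z_x$ exactly when that character lies in $\Zz\beta$. Since $\beta$ is the corresponding coroot of $G'$, this is the condition defining $\Lambda'$. Therefore
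\[
P_\tor=\Hom(\Lambda',\Qq/\Zz).
\]

The map $\iota$ is given by the boundary maps at $0$ and $\infty$. So the resulting pairing of $V\oplus J$ with $\Lambda'$ is the one defined above. Comparing with \eqref{presentation}, we see that $\Lambda$ is the annihilator of $\Lambda'$. Symmetrically, $\Lambda'$ is the annihilator of $\Lambda$.

\emph{Descent to $F$.} Let $\widetilde C$ be the fibre product over $C$ of the $z$-line and the cameral cover of $\alpha$. It is a smooth Galois cover of $C$, with group $\Gamma=W\times\{\pm1\}$, and it trivializes $\Ll$. On the cameral cover there is a canonical homomorphism from the regular centralizer to $T$ \cite[\S2.4]{Ng}. It gives a homomorphism $P\to\Pic(\widetilde C)\otimes X_*$ over $F$, which on torsion points is pull-back of cohomology classes.

Since $V=(H^1(\widetilde C,\Qq)\otimes X_*)^\Gamma$, this homomorphism maps $A$ isogenously onto the identity component of $(\Pic^0(\widetilde C)\otimes X_*)^\Gamma$. By \eqref{presentation}, it identifies $H_1(A,\Qq)$ with $V$, and $H_1(A,\Zz)$ with $\Lambda\cap V$.

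The cup product on $V\times V'$ is a rational multiple of the pairing induced by the principal polarization of $\Pic^0(\widetilde C)$. So it comes from a quasi-isogeny $\lambda:A\to A'^\vee$ over $F$. It is integral on $(\Lambda\cap V)\times(\Lambda'\cap V')$, so $\lambda$ is an isogeny. We have $L=\Lambda/(\Lambda\cap V)$, and (1) follows from \eqref{presentation} and the duality of $\Lambda$ and $\Lambda'$.

The map $\nu:X_*\otimes\Qq\to X'_*\otimes\Qq$ induces a quasi-isogeny $\nu:A\to A'$. The composite $\lambda\nu^{-1}$ is symmetric because our form is. The isometry $\nu$ takes the gradient of $p_i$ on $\ft$ to its gradient on $\ft'$, so the quasi-isogeny is the identity on $\Theta^*$. This proves (2).

Finally, the numbers in (3) depend only on the topological type of $(C^\circ,\Ll)$ with its roots and its form. This type is constant on the connected variety $\cA^\diamond$.
\end{proof}

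\subsection{Rational points and volumes}

We recall some consequences of Tate duality \cite[I.3]{Mi}. In this subsection $H^1(B)$ means $H^1(F,B)$. For an isogeny $\varphi:B_1\to B_2$, put
\[
\Sel_\varphi=B_2(F)/\varphi B_1(F)=\ker\bigl(H^1(\ker\varphi)\to H^1(B_1)\bigr).
\]
The groups $\Sel_\varphi$ and $\Sel_{\varphi^\vee}$ are exact annihilators of each other. For Haar measures that correspond under $d\varphi$, we have
\begin{equation}\label{isog}
\vol B_2(F)=\frac{\#\Sel_\varphi}{\#(\ker\varphi)(F)}\,\vol B_1(F).
\end{equation}
If $\varphi$ is symmetric, then $(\#\Sel_\varphi)^2=\#H^1(\ker\varphi)$. By \eqref{euler} we then get, as in \cite{GWZ},
\begin{equation}\label{symm}
\vol B_2(F)=|\deg\varphi|^{-1/2}\vol B_1(F).
\end{equation}
This extends to symmetric quasi-isogenies, by clearing denominators.

\begin{prop}\label{tate}
There is a constant $c>0$, independent of $\alpha$, such that
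\[
(\cT\otimes\cT)\,k_\alpha=c\,k'_\alpha.
\]
\end{prop}

\begin{proof}
Let $I$ be the image of $H^1(L)$ in $H^1(\Pi\times J)$, and put $I_1=\Sel_\lambda\times H^1(J)$. By Proposition \ref{lattice}(1) and local duality, the annihilator of $I$ is $I'$. The annihilator of $I_1$ is $\Sel_{\lambda^\vee}\times0$.

The exact sequence $0\to L\to A\times J\to P\to0$ shows that $N$ is the projection of $I\cap I_1$ to $H^1(J)$. So a class $\eta\in H^1(J')$ annihilates $N$ if and only if $(0,\eta)\in I'+(\Sel_{\lambda^\vee}\times0)$. This says that $\eta\in N'$. Hence
\[
(\cT\otimes\cT)\,k_\alpha=|2|^r\,v\cdot1_{N'},\qquad\text{where } v=\frac{\#N}{\#J(F)}\vol P(F).
\]
We must compare $v$ with $\vol P'(F)$.

Let $\Sigma\subset H^1(L)$ be the preimage of $I_1$, and $\Sigma_0\subset H^1(L')$ the preimage of $\Sel_{\lambda^\vee}\times0$. There are exact sequences
\begin{gather*}
0\to L(F)\to A(F)\times J(F)\to P(F)\to\Sigma\to N\to0,\\
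0\to L'(F)\to A'(F)\times J'(F)\to P'(F)\to\Sigma_0\to0 .
\end{gather*}
They give
\[
v=\frac{\#\Sigma}{\#L(F)}\vol A(F),\qquad\vol P'(F)=\frac{\#J'(F)\,\#\Sigma_0}{\#L'(F)}\vol A'(F).
\]

Let $Q=(\Pi\times J)/L$, the Cartier dual of $L'$. Let $\bar I_1$ be the image of $I_1$ in $H^1(Q)$. Its annihilator is $\Sigma_0$, and
\[
0\to L(F)\to\Pi(F)\times J(F)\to Q(F)\to\Sigma\to I_1\to\bar I_1\to0
\]
is exact. Applying \eqref{euler} to $Q$ and to $J$, we find
\begin{align*}
\frac{\#\Sigma}{\#L(F)}
&=\frac{\#Q(F)\,\#\Sigma_0}{\#H^1(Q)}\cdot\frac{\#\Sel_\lambda}{\#\Pi(F)}\cdot\frac{\#H^1(J)}{\#J(F)}\\
&=\Bigl|\frac{\#L'}{\#J}\Bigr|\cdot\frac{\#\Sel_\lambda}{\#\Pi(F)}\cdot\frac{\#J'(F)\,\#\Sigma_0}{\#L'(F)} .
\end{align*}
Now use \eqref{isog} for $\lambda$ and \eqref{symm} for $\lambda\nu^{-1}$:
\[
\frac v{\vol P'(F)}=\Bigl|\frac{\#L'}{\#J}\Bigr|\cdot\frac{\vol A'^\vee(F)}{\vol A'(F)}=\Bigl|\frac{\#L'}{\#J}\Bigr|\cdot|\deg(\lambda\nu^{-1})|^{-1/2}.
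\]
This is independent of $\alpha$, by Proposition \ref{lattice}(3).
\end{proof}

\begin{cor}\label{commute}
$\cT\cF=\cF'\cT$ as operators from $\cH$ to $\cH'$. In particular, Theorem \ref{main}(2) holds.
\end{cor}

\begin{proof}
Let $f\in\cS^\rs$ match $f'\in\cS'^{\,\rs}$, and fix $b\in\fc^\rs(F)$. Take $|t|$ so large that \eqref{kernel} holds for both groups and for all classes above $b$. Apply $\cT$ to \eqref{kernel} in the variable $\zeta$, and use Parseval's identity in the variable $\xi$. By Proposition \ref{tate} we obtain $\cT O_{\cF f}=c_1O_{\cF'f'}$, with $c_1>0$ independent of $f$ and $b$.

These $O_f$ are dense in $\cH$, and $\cT,\cF,\cF'$ are unitary. So the identity holds on all of $\cH$, and $c_1=1$. Since orbital integrals are locally constant, equality in $\cH'$ implies pointwise equality.
\end{proof}

\begin{rem}
Let $G=SL_2$, with the trace form. Then $K$ is a split torus acting on the plane with weights $\pm2$, and the forms of $K'$ are the orthogonal groups of the binary quadratic spaces. The varieties $A$ are elliptic curves. Let $F(\sqrt d)$ be a quadratic extension, with character $\epsilon$. With suitable Haar measures, the corresponding component of Corollary \ref{commute} is the classical identity
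\[
\gamma(x^2)\int_{F^\times}\psi\Bigl(y+\frac{ab}y\Bigr)\epsilon(-y)\,d^\times y=\gamma(d\cdot x^2)\int_{\mathrm Ny=ab}\psi(\mathrm{tr}\,y)\,dy .
\]
Here $\gamma$ denotes the Weil index, and the integral on the left is a principal value.
\end{rem}

\section{The existence of transfer}

We prove Theorem \ref{main}(1) by induction on $\dim G$. By symmetry it suffices to show that every $f\in\cS$ has a match. If $G$ is a torus, then $K=J_a$ acts trivially and $\cS=\cS^\rs$, so there is nothing to prove. We assume from now on that $G$ is not a torus.

Matching is preserved under multiplication by a locally constant function on $\fc(F)$. So the problem is local on $\fc(F)$.

\subsection{Descent}

\begin{lem}\label{descent}
If the image in $\fc(F)$ of the support of $f\in\cS$ does not meet $\fz\times\{0\}$, then $f$ has a match.
\end{lem}

\begin{proof}
Let $a_0\in\fc(F)$ lie outside $\fz\times\{0\}$. Let $\kappa(a_0)=s+e_M$ be the Jordan decomposition, and let $M$ be the centralizer of $s$. It is a proper, connected, $\theta$-stable reductive subgroup of $G$. The element $e_M\in\fp(F)$ is regular nilpotent in its Lie algebra $\fm$.

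Complete $e_M$ to an $\mathfrak{sl}_2$-triple in $\fm(F)$ with neutral element in $\fk$. This triple determines a pinning of $M$ over $F$, and $\theta\circ\Ad(\rho_M^\vee(-1))$ preserves it. Also $\theta$ inverts a maximal torus of $M$, since $s$ lies in a Cartan subspace. So $\theta|_M$ is the involution attached to this pinning in \S\ref{kostant}. We use the subscript $M$ for the corresponding objects. Let $a_M\in\fc_M(F)$ be the image of $s$. Then $\kappa_M(a_M)=\kappa(a_0)$.

Choose $x\in\ft(\bar F)$ above $a_0$, with stabilizer $W_x$. The roots of $M$ are those vanishing at $x$, and $\fc_M=\ft/W_x$. A Galois element $\tau$ acts on these data, modulo $W_x$, by $w_\tau\tau$, where $w_\tau\in W$ satisfies $w_\tau\tau x=x$. The same description applies to $G'$ and $\nu x$. So the group $M'$ obtained from $\kappa'(a_0)$ is the dual of $M$, and $\fc_{M'}=\fc_M$ over $\fc$. For $a_1\in\fc_M(F)$ above $a\in\fc^\rs(F)$, the groups $J_{a_1}$, $J'_{a_1}$ and their pairing are those attached to $a$.

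Let a superscript $\circ$ denote the locus in $\fm$, $\fp_M$ or $\fc_M$ where no root outside $M$ vanishes. The map $\fc_M^\circ\to\fc$ is \'etale, and $G\times^M\fm^\circ\cong\fg\times_\fc\fc_M^\circ$. Take the fixed points of $-\theta$. By Lemma \ref{basic}(2), the fixed locus $Gs\cap\fp$ in $G/M$ is the single orbit $K/K_M$. Hence
\[
K\times^{K_M}\fp_M^\circ\cong\fp\times_\fc\fc_M^\circ .
\]
Identify a small compact open neighbourhood of $a_M$ with one of $a_0$. Passing to the $F$-points of all twisted forms, we see that over this neighbourhood $G$ and $M$ have the same rational orbits and the same space of orbital integrals.

The two parametrizations of the orbits also agree. Indeed, by Lemma \ref{basic}(3), $\kappa_M(a_1)$ is $K(F)$-conjugate to $\kappa(a)$ when $a_1$ is near $a_M$. The same statements hold for $G'$ and $M'$. So the theorem for $M$ gives a match over a neighbourhood of $a_0$, and a partition of unity completes the proof.
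\end{proof}

\subsection{The nilpotent cone}

Write $\fp=\fz\oplus\fp_\der$, and define $\cS_\der$, $\cH_\der$ using $\fp_\der$ and the same group $K$. Then $\cS=C_c^\infty(\fz(F))\otimes\cS_\der$. The operator $\cT$ acts on the second factor only, and $\cF$ is a tensor product whose first factor is the same for $G$ and $G'$. So Corollaries \ref{unitary} and \ref{commute} and Lemma \ref{descent} hold for $\cS_\der$, and it suffices to treat this space.

Fix a square $t\in F^\times$ with $|t|<1$, and put
\[
(\delta f)(X)=|t|^{\frac12\dim\fp_\der}f(tX).
\]
This operator preserves matrix coefficients, so it induces a unitary operator on $\cH_\der$. Also $\cF\delta=\delta^{-1}\cF$. Since $t$ is a square, \eqref{scale} shows that $t\kappa(a)$ is $K(F)$-conjugate to $\kappa(t\cdot a)$. Thus $O_{\delta f}(a,\xi)$ is a constant multiple of $O_f(t\cdot a,\xi)$. Hence $\delta$ and $\delta^{-1}$ preserve the property of having a match.

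Let $\mathcal G$ be the space of germs at $a=0$ of the functions $O_f$, for $f\in\cS_\der$.

\begin{lem}\label{germs}
$\mathcal G$ is finite dimensional, and every eigenvalue of $\delta$ on $\mathcal G$ has modulus less than $1$.
\end{lem}

\begin{proof}
If $f$ vanishes on the nilpotent cones, then $O_f$ vanishes near $0$. So $\mathcal G$ is a quotient of the sum over $u$ of the $K_u(F)$-coinvariants of the test functions on the nilpotent cone of $\fp_u(F)$. By \cite{KR} and the finiteness of Galois cohomology, there are finitely many nilpotent orbits in all. Each contributes at most one dimension.

Let $B\subset\fc_\der(F)$ be the set of integral points, and let $\|\cdot\|_m$ be the $L^2$ norm over $t^m\cdot B$. If the germ of $O_f$ is an eigenvector with eigenvalue $c$, then for large $m$
\[
\|O_f\|_{m+1}=\|O_{\delta f}\|_m=|c|\,\|O_f\|_m ,
\]
where $|c|$ is the complex modulus. These norms are nonzero, and they tend to $0$ because $O_f\in\cH_\der$. So $|c|<1$.
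\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\mathcal Q$ be the quotient of $\cS_\der$ by the subspace of functions that have a match. If $O_f$ vanishes near $0$, we can cut $f$ off near the nilpotent cones without changing $O_f$. Then $f$ has a match, by Lemma \ref{descent}. So $\mathcal Q$ is a quotient of $\mathcal G$, compatibly with $\delta$.

By Corollary \ref{commute}, $\cF$ induces an automorphism of $\mathcal Q$, and this automorphism conjugates $\delta$ to $\delta^{-1}$. The eigenvalues of $\delta$ on $\mathcal Q$ are therefore stable under inversion. By Lemma \ref{germs} they all have modulus less than $1$. Hence $\mathcal Q=0$.
\end{proof}

\end{document}
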